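\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\tM}{\widetilde M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\flux}{flux}
\DeclareMathOperator{\area}{area}

\begin{document}

\title{Robust transitivity and stable ergodicity on Seifert manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a Seifert manifold over a hyperbolic orbifold has a robustly transitive or stably ergodic diffeomorphism acting with finite order on the base, then the manifold or a double cover of it carries an Anosov flow. Neither partial hyperbolicity nor integrability is assumed. For three exceptional fibers and first homology of odd order, such diffeomorphisms exist exactly when Anosov flows do. In particular, infinitely many aspherical $3$-manifolds with taut foliations have no robustly transitive and no stably ergodic diffeomorphism.
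\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold. A diffeomorphism of $M$ is \emph{robustly transitive} if all its $C^1$-small perturbations have a dense orbit. A diffeomorphism preserving a smooth volume is \emph{stably ergodic} if all the volume preserving $C^2$-diffeomorphisms that are $C^1$-close to it are ergodic. We are interested in the restrictions that these properties put on the topology.

In 1982, Ma\~n\'e \cite{Man82} showed that a robustly transitive surface diffeomorphism is Anosov, so that the surface is the torus. Dimension three is richer. Grayson, Pugh and Shub \cite{GPS94} in 1994, and Bonatti and D\'iaz \cite{BD96} in 1996, obtained stably ergodic and robustly transitive diffeomorphisms from the geodesic flow of a hyperbolic surface. These examples are isotopic to the identity and live on Seifert manifolds.

In the opposite direction, both properties force a dominated splitting \cite{DPU99,BDP03,AM07}. We call a diffeomorphism of a $3$-manifold \emph{partially hyperbolic} if it has a dominated splitting into three line bundles $E^s\oplus E^c\oplus E^u$, with $E^s$ uniformly contracted and $E^u$ uniformly expanded. Much is known in that case. In 2008, Burago and Ivanov \cite{BI08} used the stable foliation to build surfaces tangent to $E^s\oplus E^c$, and from them a Reebless foliation. In 2018, Hammerlindl, Potrie and Shannon \cite{HPS18} proved that a Seifert manifold with hyperbolic base and a transitive partially hyperbolic diffeomorphism carries an Anosov flow. Transitivity was later removed in \cite{HP25}, and the partially hyperbolic diffeomorphisms of Seifert manifolds that are homotopic to the identity were classified in \cite{BFFP23}.

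Robustly transitive and stably ergodic diffeomorphisms need not be partially hyperbolic \cite{BV00,NORH21}. They may have only a splitting $E^{cs}\oplus E^u$, with no invariant line inside the plane $E^{cs}$. The obstructions known for such maps assume some integrability of $E^{cs}$ \cite{DPU99,Pot15}. In his 2018 ICM address, Potrie asked whether there is even one $3$-manifold without robustly transitive, or without stably ergodic, diffeomorphisms \cite[Question 1]{Pot18}. This is the first case of the following problem.

\begin{problem}
Determine which $3$-manifolds, and which isotopy classes, contain robustly transitive or stably ergodic diffeomorphisms.
\end{problem}

Here we treat Seifert manifolds. By this we always mean a closed orientable Seifert fibered $3$-manifold whose base is an orientable hyperbolic orbifold $\Sigma=\HH^2/\Gamma$. The group $\Gamma$ is the quotient of $\pi_1(M)$ by its center. A diffeomorphism \emph{acts with finite order on the base} if the outer automorphism of $\Gamma$ that it induces has finite order. This includes every diffeomorphism homotopic to the identity.

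\begin{maintheorem}\label{thm.A}
Suppose that a Seifert manifold $M$ has a robustly transitive or stably ergodic diffeomorphism which acts with finite order on the base. Then $M$, or a double cover of $M$, carries an Anosov flow.
\end{maintheorem}

When $\Sigma$ is a sphere with three cone points, every diffeomorphism acts with finite order on the base. We then obtain a classification of manifolds.

\begin{maintheorem}\label{thm.B}
Let $M$ be a Seifert manifold over a sphere with three cone points, with $H_1(M;\Z)$ of odd order. The following are equivalent:
\begin{enumerate}
\item $M$ has a robustly transitive diffeomorphism;
\item $M$ has a stably ergodic diffeomorphism;
\item $M$ has a stably ergodic diffeomorphism that is not partially hyperbolic;
\item $M$ has an Anosov flow.
\end{enumerate}
\end{maintheorem}

Infinitely many of these manifolds have taut foliations and no Anosov flow; explicit ones are given in Section \ref{sec.examples}. Thus the obstruction in Theorem \ref{thm.A} is detected neither by asphericity nor by the existence of a taut foliation.

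We do not construct any foliation of $M$. We work instead with the order on the universal cover $\tM$ defined by the curves transverse to $E^{cs}$, in the way one studies causality in Lorentzian geometry \cite{HE73}. Say that a dominated splitting $TM=E^{cs}\oplus E^u$ is \emph{area-contracting} if $E^u$ is a uniformly expanded line bundle and the area of $E^{cs}$ is uniformly contracted. Orient $E^u$ on $\tM$. A \emph{future set} is an open set which no curve positively transverse to $E^{cs}$ can leave. Our main tool is the next result.

\begin{maintheorem}\label{thm.C}
Suppose that a $C^\infty$-diffeomorphism of a closed $3$-manifold $M$ has an area-contracting splitting. Then:
\begin{enumerate}
\item no closed curve in $\tM$ is transverse to $E^{cs}$;
\item every connected future set in $\tM$ is simply connected.
\end{enumerate}
\end{maintheorem}

To prove it, we iterate a disc until its area transverse to $E^u$ is tiny. Near such a disc one can build a foliation, and we adapt the arguments of Haefliger and Novikov \cite{Nov65,CC} to this partially defined foliation. To deduce Theorem \ref{thm.A}, we produce a vector field nowhere tangent to the fibers. This is also the goal in \cite{HPS18}, where the vector field is the center direction. We have no such direction, and we obtain it from the displacement of a well chosen lift of an iterate. The idea of adjusting the lift by the center of $\pi_1(M)$ comes from \cite{BFFP23}.

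Section \ref{sec.prelim} collects the results that we quote and the basic facts on future sets. Theorem \ref{thm.C} is proved in Section \ref{sec.C} and Theorem \ref{thm.A} in Section \ref{sec.A}. Section \ref{sec.examples} contains the proof of Theorem \ref{thm.B} and the examples.

\section{Preliminaries}\label{sec.prelim}

From now on $M$ has dimension three. We begin with the known consequences of robust dynamics.

\begin{lemma}\label{lem.reduction}
A robustly transitive or stably ergodic diffeomorphism of $M$ is $C^1$-approximated by $C^\infty$-diffeomorphisms $f$ without wandering points such that either
\begin{itemize}
\item $f$ is transitive and partially hyperbolic, or
\item $f$ or $f^{-1}$ has an area-contracting splitting.
\end{itemize}
\end{lemma}

\begin{proof}
A close smooth approximation of a robustly transitive diffeomorphism is robustly transitive. By \cite{BDP03} it has a dominated splitting, and in the finest one the volume of the first bundle is uniformly contracted and that of the last bundle is uniformly expanded. This gives the two alternatives.

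A stably ergodic diffeomorphism is approximated by smooth volume preserving ones \cite{Avi10}. These are stably ergodic, so they have a dominated splitting \cite{AM07} (see also \cite{BFP06}). After passing to the inverse if necessary, a line bundle dominates a plane bundle. Since the Jacobian is one, the line is uniformly expanded and the area of the plane is uniformly contracted.
\end{proof}

\begin{theorem}[\cite{HPS18}]\label{thm.HPS}
A Seifert manifold with a transitive partially hyperbolic diffeomorphism carries an Anosov flow.
\end{theorem}

\begin{theorem}[\cite{Ghy84,Bar96,Ham20}]\label{thm.horizontal}
For a Seifert manifold $M$ with base $\Sigma$, the following are equivalent: $M$ has a vector field nowhere tangent to the fibers; $M$ finitely covers the unit tangent bundle $T^1\Sigma$; $M$ carries an Anosov flow.
\end{theorem}

Weiss \cite[Lemma 2.2]{Wei05} proved that a Serre microfibration with weakly contractible fibers is a Serre fibration. We use the following consequence.

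\begin{lemma}\label{lem.weiss}
Let $W$ be an open subset of a fiber bundle over a manifold. If $W$ meets each fiber in a nonempty contractible set, then any two sections with values in $W$ are homotopic through such sections.
\end{lemma}

In the rest of this section and in Section \ref{sec.C}, $f$ is a $C^\infty$-diffeomorphism with an area-contracting splitting. We assume that $M$ and $E^u$ are oriented and that $f$ preserves both orientations. This holds after taking a finite cover and an iterate, which does not affect Theorem \ref{thm.C}. Recall that $E^u$ is uniquely integrable and that it has no closed leaf.

A piecewise $C^1$ curve is \emph{positive} if all its one-sided derivatives point to the positive side of $E^{cs}$. In $M$ or in $\tM$, write $x\ll y$ if a positive curve goes from $x$ to $y$. This relation is open and transitive, and it is preserved by $f$ and by its lifts. Put
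\[
I^+(x)=\{y: x\ll y\},\qquad I^-(x)=\{y:y\ll x\}.
\]
An open set $P$ is a future set exactly when $I^+(x)\subset P$ for all $x\in P$. \emph{Past sets} are defined using $I^-$. Reversing the orientation of $E^u$ exchanges the two notions.

\begin{lemma}\label{lem.boundary}
Let $P$ be a future set and $x\in\partial P$. Then $I^+(x)\subset P$ and $I^-(x)\cap\overline P=\emptyset$. In particular, a positive curve meets $\partial P$ at most once. Moreover, $\partial P$ is a properly embedded $C^1$ surface tangent to $E^{cs}$, and it contains a disc of uniform size around each of its points.
\end{lemma}

\begin{proof}
If $w\in\overline P$ and $w\ll y$, then the open set $I^-(y)$ meets $P$, so $y\in P$. This gives the first two assertions. Take coordinates at $x$ in which $E^{cs}(x)$ is horizontal. Given $\eps>0$, all the ascending segments of slope greater than $\eps$ are positive in a ball whose radius depends only on $\eps$. Hence, in a cylinder of uniform size around $x$, the set $\partial P$ is the graph of an $\eps$-Lipschitz function. Since $\eps$ is arbitrary, $\partial P$ has tangent plane $E^{cs}(x)$ at $x$.
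\end{proof}

The second part of the next lemma is the usual construction for taut foliations \cite{Sul76}.

\begin{lemma}\label{lem.taut}
In $M$ we have $x\ll y$ for all $x,y$. There is a smooth closed $2$-form $\omega$ on $M$ which is positive on $E^{cs}$. If $\gamma$ is a smooth embedded closed positive curve, we can take the kernel of $\omega$ to be tangent to $\gamma$.
\end{lemma}

\begin{proof}
Suppose that $P=I^+(x)$ is not all of $M$. Then $\partial P$ is a nonempty compact surface tangent to $E^{cs}$, so the area of $f^n(\partial P)=\partial f^n(P)$ tends to zero. This contradicts Lemma \ref{lem.boundary}.

Thus every point lies on a closed positive curve, which we can make smooth and embedded. Such a curve has a tubular neighborhood $S^1\times D^2$ in which all the circles $S^1\times\{\ast\}$ are positive. Pulling back a bump form from $D^2$, we get a closed $2$-form which is nonnegative on $E^{cs}$ and positive on it near the curve. A finite sum of these forms is positive everywhere. If $\gamma$ is given, use it as one of the curves, and choose the other tubes disjoint from $\gamma$ by general position.
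\end{proof}

In particular, a nonempty past set in $\tM$ which is invariant under $\pi_1(M)$ is all of $\tM$.

\section{Proof of Theorem \ref{thm.C}}\label{sec.C}

For (2), it suffices to show that if $P\subset\tM$ is a future set, then every loop in $\partial P$ is null-homotopic in $\partial P$. Indeed, a loop in $P$ bounds a disc transverse to $\partial P$. We replace the outermost subdiscs with boundary in $\partial P$ by discs in $\partial P$, and then push the result into $P$ along a positive flow.

We therefore have to exclude two cases.
\begin{itemize}
\item[(I)] Some smooth embedded closed positive curve $\gamma\subset M$ is null-homotopic.
\item[(II)] For some future set $P\subset\tM$, there is a loop in $\partial P$ which is essential in $\partial P$.
\end{itemize}
Embeddedness in (I) is obtained by a small perturbation. We treat both cases at the same time.

\subsection*{Step 1: iterating a disc}
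Let $\omega_0$ be given by Lemma \ref{lem.taut}, with kernel tangent to $\gamma$ in case (I). Let $D$ be the closed unit disc, and let $u_0:D\to\tM$ be a Lipschitz map spanning a lift of $\gamma$, or the loop in (II). Fix a number
\[
A>\int_D|u_0^*\omega_0|.
\]
Let $n$ be a large integer and $\tilde f$ a lift of $f$. Put $\omega=f^n_*\omega_0$. Let $X$ be the positive unit vector field spanning the kernel of $\omega$, and let $\varphi_t$ be its flow, which preserves $\omega$. Areas of surfaces transverse to $X$ will be measured with $\omega$. For a Lipschitz map $u$ from a plane domain to $\tM$, define
\[
\flux(u)=\int|u^*\omega|.
\]
Then $\flux(\tilde f^n\circ u_0)<A$. The flux does not change if $u$ is replaced by $\xi\mapsto\varphi_{\eta(\xi)}(u(\xi))$, where $\eta$ is a Lipschitz function.

As $n\to\infty$, domination implies that $X$ converges uniformly to the positive unit section of $E^u$. By unique integrability, $\varphi_t$ converges to the unit speed flow $\varphi^u_t$ along unstable leaves, uniformly for bounded $t$. Area contraction implies that the area of any fixed disc transverse to $E^u$ tends to infinity.

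In case (I), put $S=\emptyset$, and note that $f^n(\gamma)$ is a closed orbit of $X$. In case (II), let $S$ be a smooth properly embedded surface obtained from $\tilde f^n(\partial P)$ by a small displacement along the orbits of $X$, with tangent planes $1/n$-close to $E^{cs}$. Each orbit meets $S$ at most once, and $S$ contains a disc of uniform size around each of its points. Hence there is $\eps_0>0$ such that, for all large $n$, if $S$ meets a set of diameter less than $\eps_0$, then every point of that set can be moved into $S$ by some $\varphi_t$ with $|t|<1/4$.

\subsection*{Step 2: plaques and boxes}
We now make some choices that do not depend on $n$. Take finitely many disjoint smooth embeddings in $M$ of the closed disc of radius $3$, transverse to $E^u$ and with images of diameter less than $\eps_0$. Denote by $R_j(r)$ the images of the disc of radius $r$. We require that every unstable arc of length one meet the interior of some $R_j(1)$. To achieve this, start from a family that may overlap. Replace its members, one at a time, by finitely many smaller discs which are shifted along the leaves to different levels and miss the previous ones.

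The unstable leaf of a point $x$ crosses interiors of discs $R_j(1)$ at four times, lying in $[-4,-3]$, $[-2,-1]$, $[1,2]$ and $[3,4]$. Choose a smooth closed square $Q$ centered at $x$ and transverse to $E^u$. Take it so small that $\varphi^u$ is injective on $Q\times[-6,6]$, and that all the leaves through $Q$ cross the same four interiors at the same times, up to an error less than $1/10$. Let $Q'\subset Q$ be the concentric square of half the size. Select squares $Q_1,\dots,Q_m$ such that the interiors of the sets $\varphi^u_{[-1/2,1/2]}(Q_i')$ cover $M$.

For large $n$, the sets $\varphi_{[-5,5]}(Q_i)$ are embedded flow boxes. Their lifts to $\tM$ will be called \emph{boxes of type $i$}. Each has coordinates $(q,t)\in Q_i\times[-5,5]$, and its \emph{core} is $Q_i'\times[-1/2,1/2]$. There is $\beta>0$, independent of $n$, such that every ball of radius $\beta$ lies in a core.

Let $\Pi(r)\subset\tM$ be the union of $S$ and of those lifts of the discs $R_j(r)$ for which the corresponding lift of $R_j(3)$ misses $S$. It is a properly embedded surface with boundary, transverse to $X$. Consider the two discs that cross a given box near the times in $[1,2]$ and $[3,4]$. By the choice of $\eps_0$, at most one of them has been discarded. The same holds for negative times. So every box has a \emph{floor} below its core and a \emph{roof} above it, both graphs over $Q_i$ contained in $\Pi(1)$. In particular, every orbit meets $\Pi(1)$ within time $5$, in both directions.

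Put $\Pi=\Pi(r)$, where $r\in(1,2)$ is chosen so that, in case (I), the lifts of $f^n(\gamma)$ miss $\partial\Pi$. For large $n$,
\begin{equation}\label{eq.plaques}
\text{each disc of $\Pi\setminus S$ has area greater than $A$.}
\end{equation}

\subsection*{Step 3: a foliation near a thin set}
Let $\mu$ be the volume form with $i_X\mu=\omega$. It is invariant under $\varphi_t$. For a compact set $T\subset\tM$, put $|T|=\mu(\varphi_{[0,1]}(T))$. The next lemma moves the non-integrability of a plane field into holes that avoid a given set. Holes of this kind go back to Thurston \cite{Thu76}.

\begin{lemma}\label{lem.foliation}
For all large $n$ the following holds. If $T_0\subset\tM$ is compact and $|T_0|\leq 11A$, then some neighborhood of $T_0\cup\Pi(2)$ has a smooth foliation $\F$ transverse to $X$ such that each component of $\Pi(2)$ lies in a leaf.
\end{lemma}

\begin{proof}
Fix $2=r_0<r_1<\dots<r_m<3$. There is $a>0$, independent of large $n$, with the following property. If a point $(q,t)$ of a box of type $i$ lies in $\Pi(r_{i-1})$ and $|t|\leq 9/2$, then it lies on a graph over the $a$-ball around $q$ in $Q_i$ which is contained in $\Pi(r_i)$. The oscillation of these graphs tends to zero with $a$, uniformly in large $n$. We take $a$ small, and we fix in each $Q_i$ a grid whose cells have diameter less than $a/4$.

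\smallskip
\emph{Collapsing in the squares.} We define compact sets $T_0\subset T_1\subset\dots\subset T_m$ with
\begin{equation}\label{eq.size}
|T_i|\leq 122\,|T_{i-1}|+11.
\end{equation}
In particular, all the $|T_i|$ will be bounded independently of $n$. Suppose that $T_{i-1}$ is given. For each box $B$ of type $i$, let $E_B\subset Q_i$ be the projection of $T_{i-1}\cap B$. The sets $E_B\times[0,1]$ are disjoint and lie in $\varphi_{[-5,6]}(T_{i-1})$, so
\[
\sum_B\area(E_B)\leq 11\,|T_{i-1}|.
\]
The areas of the cells tend to infinity with $n$. Hence, for large $n$, each $E_B$ misses an open disc in every cell.

Let $G$ be a union of very thin strips around the lines of the grid. Collapse the middle of each strip onto its line, and cut off this map near $\partial Q_i$. We get a smooth map which is the identity outside $G$ and near $\partial Q_i$, which sends $G$ into $G$, and which has rank at most one near the edges of the cells that meet $Q_i'$. Precede it by a diffeomorphism supported in the interiors of these cells, which enlarges the discs missed by $E_B$ until they almost fill the cells. The composition $\rho_B:Q_i\to Q_i$ is the identity near $\partial Q_i$, moves points by less than $a/2$, has rank at most one near $E_B\cap Q_i'$, and satisfies $\rho_B(E_B)\subset E_B\cup G$. If $E_B$ is empty, take $\rho_B$ to be the identity.

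Only finitely many $E_B$ are nonempty, and we choose the corresponding sets $G$ with total area less than one. Let $T_i$ be the union of $T_{i-1}$ and the sets $\rho_B(E_B)\times[-5,5]$. Then \eqref{eq.size} holds.

\smallskip
\emph{Lifting to the boxes.} On the part of $B$ between the floor and the roof, we construct a smooth self-map
\[
\Psi_i(q,t)=(\rho_B(q),\psi(q,t)),\qquad \partial_t\psi>0,
\]
which is the identity near the sides. We require that it preserve the floor and the roof, that it send $\Pi(r_{i-1})$ into $\Pi(r_i)$, and that near $\Pi(r_{i-1})$ it preserve the flow time from $\Pi(3)$.

Given $q_0$, let $b_1<\dots<b_k$ be the functions whose graphs pass through the points of $\Pi(r_{i-1})$ over $q_0$, from the floor to the roof. For $q$ near $q_0$, every point of $\Pi(r_{i-1})$ over $q$ in this part of $B$ lies on one of these graphs. Set
\[
\psi(q,t)=t+b_j(\rho_B(q))-b_j(q)\quad\text{for $t$ near $b_j(q)$},
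\]
and interpolate monotonically, keeping $|\psi(q,t)-t|$ small. Near $\partial Q_i$ take $\psi(q,t)=t$. A partition of unity in $q$ glues these local definitions and preserves the requirements. If $a$ was chosen small enough, $\Psi_i$ moves points by less than $\beta/m$. We extend $\Psi_i$ by the identity to the rest of $\tM$. It may be discontinuous along floors and roofs.

\smallskip
\emph{The foliation.} Let $\alpha_m$ be a smooth $1$-form on $\tM$ with $\alpha_m(X)>0$ which, near $\Pi(r_m)$, is the differential of the flow time from $\Pi(3)$. Put $\alpha_{i-1}=\Psi_i^*\alpha_i$. By descending induction, $\alpha_{i-1}(X)>0$ and $\alpha_{i-1}$ equals the same differential near $\Pi(r_{i-1})$. In particular it is smooth across floors and roofs.

Take $y_0\in T_0$ and put $y_i=\Psi_i(y_{i-1})\in T_i$. All these points lie within distance $\beta$ of $y_0$. So, for some $i$, the point $y_{i-1}$ lies in the core of a box of type $i$. Near it $\Psi_i$ has rank at most two, and therefore $\alpha_{i-1}\wedge d\alpha_{i-1}=0$ there. Pulling back successively, we find that $\alpha_0\wedge d\alpha_0=0$ near $y_0$. Thus $\ker\alpha_0$ defines the required foliation.
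\end{proof}

\subsection*{Step 4: a minimal disc}
Fix $n$ so large that all of the above holds. Consider the smooth maps $u:D\to\tM$ which are transverse to $\Pi$ and to $\partial\Pi$, have $\flux(u)<A$, and satisfy the following boundary condition. In case (I), $u|_{\partial D}$ parametrizes a lift of $f^n(\gamma)$. In case (II), it is an essential loop in $S$. Such maps exist, by Step 1 and approximation. Choose one for which
\[
\text{the number of components of $u^{-1}(\Pi)$ is minimal.}
\]

The area formula gives $|u(D)|\leq\flux(u)<A$. So $u(D)$ has a relatively compact open neighborhood $U$ with $|\overline U|<A$. Apply Lemma \ref{lem.foliation} to $T_0=\varphi_{[-5,5]}(\overline U)$ to obtain $\F$. Define
\[
Z=\{\varphi_t(y):\ y\in U,\ \varphi_s(y)\notin\Pi\text{ for all $s$ strictly between $0$ and $t$}\}.
\]
Then $U\subset Z\subset T_0$. A point of $Z\setminus\Pi$ stays in $Z$ when it flows in either direction, up to and including its first meeting with $\Pi$. Also, since $\Pi(2)$ is tangent to $\F$, for every compact subset $K$ of a leaf there is $t_0>0$ such that
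\begin{equation}\label{eq.off}
\varphi_t(K)\cap\Pi=\emptyset\quad\text{for }0<|t|\leq t_0.
\end{equation}

Let $\G=u^*\F$. It is an orientable singular foliation of $D$. It is nonsingular along $\partial D$, which is a transversal in case (I) and a leaf in case (II). Perturb $u$ slightly in the interior of $D$, keeping all its properties and keeping its image in $U$, to put it in Haefliger's general position \cite{CC}. Thus the singularities of $\G$ are finitely many Morse centers and saddles, they are sent to distinct leaves of $\F$, and these leaves do not meet $\Pi$.

A \emph{cycle} is a closed leaf of $\G$, or a saddle together with one homoclinic separatrix. A cycle $c$ bounds a closed disc $D_c\subset D$, and $u(c)$ lies in a leaf $L$ of $\F$. A \emph{cap} for $c$ is a Lipschitz map $v:D_c\to L$ with $v=u$ on $c$ and $v(D_c)\subset Z$. We call $c$ \emph{good} if, for every $\eps>0$, it has a cap with
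\[
\flux(v)<\flux(u|_{D_c})+\eps.
\]
The holonomy of $\F$ along a good cycle is trivial.

\begin{lemma}\label{lem.miss}
If $c$ is a good cycle in the interior of $D$, then $u(c)\cap\Pi=\emptyset$.
\end{lemma}

\begin{proof}
Suppose that $u(c)$ meets $\Pi$. Then $c$ is a closed leaf, by general position. Just outside $c$, the map $u$ lies on one side of $L$, say the positive side. Replace $u$ on $D_c$ by a cap, keeping the total flux below $A$. Then flow forward for a small nonnegative time, which is positive on $D_c$ and vanishes outside a small neighborhood of $D_c$. The flux does not change, and by \eqref{eq.off} the new map misses $\Pi$ on that neighborhood. After smoothing, we have removed at least one component of $u^{-1}(\Pi)$ and created none. This contradicts minimality.
\end{proof}

\subsection*{Step 5: pushing caps}
A \emph{push} of a cap $v$ is a map $\xi\mapsto\varphi_{\eta(\xi)}(v(\xi))$ with $\eta$ Lipschitz and with image in one leaf. We need to push caps by a uniform amount.

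\begin{lemma}\label{lem.push}
Given $\ell>0$, there are $\delta,C>0$ with the following property. Let $c$ be a cycle such that $u(c)$ has length less than $\ell$ and misses $\Pi$, and let $\xi_0\in c$. Suppose that $c$ has a cap of flux less than $b\leq A$. Then there are a cap $v$ of flux less than $b$ and a collar $N$ of $c$ in $D_c$, with $v(N)$ as close to $u(c)$ in the leaf as we wish, such that:
\begin{enumerate}
\item there is a continuous family of pushes $v_s$, $|s|\leq\delta$, with $\eta_s(\xi_0)=s$ and $|\eta_s|\leq C|s|$;
\item if $v_s(N)$ misses $\Pi$, then so does $v_s(D_c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start from the given cap. Modify it near $c$, inside $U\setminus\Pi$ and keeping its flux below $b$, so that on a collar $N$ it is a short homotopy from $u|_c$ to a smooth immersed loop of length less than $\ell+1$ with only transverse double points. We simplify the cap on the remaining disc by a tower argument, as in the proof of the loop theorem.

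Lift it to the universal cover of $L$, which is a plane or a sphere. The lifted loop is a finite connected graph. Its complementary regions are relatively compact open discs and possibly one noncompact annulus. If a region is not entirely covered by the cap, compose the cap with a retraction of that region onto its frontier; for a disc, retract from a missed point. This increases neither the flux nor the image. The image is now a compact set $K$, made of the graph and of some complementary discs, which we call faces.

If $K$ is not simply connected, lift to the universal cover of an open regular neighborhood of $K$ and repeat. The number of double points of the loop then drops. Otherwise the graph itself would lift, which is impossible because its fundamental group surjects onto $\pi_1(K)$. So we end with a simply connected $K$, lying in a surface immersed in $L$. This defines $v$. The set $K$ is mapped into $Z\subset T_0$. Its faces are entirely covered, so their total area is less than $A$.

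By compactness, there are $r,a_0>0$ such that the leafwise $r$-ball around any point of $T_0$ is an embedded disc of area at least $a_0$. Consider a shortest path from a point of a face to the boundary of that face. Along it, up to distance $r$ from its end, balls of radius $r$ with centers $2r$ apart are disjoint and lie in the face. So the path has length at most $2r(A/a_0+2)$. It follows that any two points of $K$ are joined in $K$ by a path of length bounded in terms of $\ell$.

Holonomy along leafwise paths of bounded length in $T_0$ is defined for $|s|\leq\delta$ and multiplies flow times by at most $C$, for uniform $\delta$ and $C$. Since $K$ is compact and simply connected, it can be pushed to nearby leaves. The set of parameters $s$ reached in this way is open, and the uniform bound shows that it is closed in $[-\delta,\delta]$. The push extends over the short collar. This proves (1).

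Suppose that $v_s(N)$ misses $\Pi$ but some pushed face meets $\Pi$. It cannot meet $S$, since $S$ is a union of leaves and would then contain $v_s(N)$. So it meets a disc of $\Pi\setminus S$. The preimage of this disc is a compact subset of the open face, and therefore covers the whole disc. Pushing preserves area, so this contradicts \eqref{eq.plaques}.
\end{proof}

By (2) and the definition of $Z$, we have $v_s(D_c)\subset Z$ provided that $v_{s'}(N)$ misses $\Pi$ for all $s'\neq s$ between $0$ and $s$.

\begin{lemma}\label{lem.limits}
Let $\Lambda$ be a cycle, or the union of two cycles through one saddle. Let $c_k$ be closed leaves, disjoint from $\Lambda$, which converge to $\Lambda$.
\begin{enumerate}
\item Suppose that the discs $D_{c_k}$ decrease to the union of the discs bounded by the cycles of $\Lambda$. If these cycles are good, then $c_k$ is good for large $k$.
\item Suppose that the discs $D_{c_k}$ increase inside $D_c$, where either $\Lambda=c$, or $\Lambda=c\cup c'$ with $c'\subset D_c$ good. If all the $c_k$ are good, then $c$ is good.
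\end{enumerate}
\end{lemma}

\begin{proof}
Let $L$ be the leaf containing $u(\Lambda)$. Near $\Lambda$ we can write $u(\xi)=\varphi_{\tau(\xi)}(u_*(\xi))$, where $u_*$ takes values in a small compact neighborhood of $u(\Lambda)$ in $L$, and $\tau$ is smooth and vanishes on $\Lambda$. On $c_k$ the function $\tau$ is small and nowhere zero. The lengths of the loops $u(c_k)$ are bounded, so Lemma \ref{lem.push} applies with fixed constants.

(1) By Lemma \ref{lem.miss}, $u(\Lambda)$ misses $\Pi$. Take caps for the cycles of $\Lambda$ from Lemma \ref{lem.push}, and push them to the leaf of $u(c_k)$. Their collars miss $\Pi$ during the push, so they stay in $Z$. On the region between $\Lambda$ and $c_k$, move $u$ along $X$ into the same leaf; this stays in $U$. Together these maps form a cap for $c_k$. Its flux is that of the chosen caps plus that of $u$ on the region in between. How large $k$ must be does not depend on the caps. Hence $c_k$ is good.

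(2) Fix a large $k$. By Lemma \ref{lem.miss}, $u(c_k)$ misses $\Pi$. Take a cap for $c_k$ from Lemma \ref{lem.push}, and push it to $L$, that is, to the parameter $s=-\tau(\xi_0)$. Before this parameter is reached, the collar misses $\Pi$ by \eqref{eq.off}. So the pushed cap lies in $Z$. Extend it by $u_*$ on the region between $c_k$ and $\Lambda$, and by a cap for $c'$ if $c'$ is present. Adding the fluxes shows that $c$ is good.
\end{proof}

\subsection*{Step 6: conclusion}
We claim that every cycle is good. Small closed leaves around a center are good, since we can move their discs along $X$ into a plaque of $\F$ inside $U$.

Suppose that some cycle is bad, and order the bad cycles by inclusion of their discs. Consider a strictly decreasing sequence of bad closed leaves. By Poincar\'e--Bendixson theory, and since no separatrix joins two different saddles, it converges to a center or to a set $\Lambda$ as in Lemma \ref{lem.limits}(1). The first case is excluded. In the second, one of the cycles of $\Lambda$ is bad. By Zorn's lemma there is therefore a bad cycle $c$ such that all the other cycles in $D_c$ are good.

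Suppose that a leaf in $D_c$ spirals onto a cycle or a union of two cycles. The holonomy along this limit set is nontrivial, so the set contains $c$. The leaf crosses a transversal at $c$ in a monotone sequence, so this can happen in only one time direction. In the other direction the leaf must end at a saddle. But a spiraling leaf is accompanied by an interval of spiraling leaves, and there are only finitely many separatrices. So no leaf in $D_c$ spirals.

It follows that the leaves starting just inside $c$ are closed. They converge to $c$, or to the union of $c$ with a second cycle $c'\subset D_c$ through the same saddle. By Lemma \ref{lem.limits}(2), $c$ is good. This contradiction proves the claim.

In case (I), take a leaf which enters $D$ through $\partial D$ and is not a separatrix. It spirals onto one or two cycles. This is impossible, since they are good and have trivial holonomy. In case (II), the cycle $\partial D$ is good, so $u|_{\partial D}$ is null-homotopic in $S$, against its choice. This proves Theorem \ref{thm.C}. \qed

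\section{Proof of Theorem \ref{thm.A}}\label{sec.A}

By Lemma \ref{lem.reduction} and Theorem \ref{thm.HPS}, we may assume that $f$ is smooth, has no wandering points, has an area-contracting splitting, and acts with finite order on the base. If $E^u$ is not orientable, replace $M$ by the double cover that orients it. We will show that $M$ then carries an Anosov flow.

Write $\pi=\pi_1(M)$. The fibers are the orbits of a circle action, generated by a vector field $Y$. Let $\theta_t$ be the lifted flow on $\tM$, normalized so that $z=\theta_1$ generates the center of $\pi$. After replacing $f$ by an iterate, we can choose a lift $g$ to $\tM$ which preserves all orientations, commutes with $z$, and acts trivially on $\Gamma$. Thus
\begin{equation}\label{eq.twist}
g\gamma g^{-1}=\gamma z^{\kappa(\gamma)}\quad\text{for all }\gamma\in\pi,
\end{equation}
where $\kappa(\gamma)\in\Z$. The backward recurrent points of $f$ are dense. Indeed, this holds for any homeomorphism of $M$ without wandering points, and it passes to iterates and to double covers.

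In this section $\ll$ is the relation on $\tM$. By Theorem \ref{thm.C}(1), $x\ll x$ never holds. We let $X$ be any smooth positive vector field on $M$, and $\varphi_t$ its lifted flow.

\subsection*{Step 1: moving one point forward moves all points forward}
The next proof uses the fact that a compact invariant set saturated by surfaces transverse to $E^u$ is a repeller, as in \cite{BW05}.

\begin{lemma}\label{lem.all}
Let $h$ be a homeomorphism of $\tM$ which preserves $\ll$ and commutes with $g$ and with $\pi$. Suppose that $x_0\ll hx_0$ for some $x_0$. Then there is $k\geq1$ such that $x\ll h^kx$ for all $x$. Moreover, for all $x,y$ there is $j\in\Z$ with $y\ll h^jx$.
\end{lemma}

\begin{proof}
Consider the set
\[
K=\{x\in\tM:\ x\ll h^jx\text{ holds for no }j\in\Z\}.
\]
It is closed, and invariant under $g$ and $\pi$. By Lemma \ref{lem.boundary}, it contains the boundary of every $h$-invariant future or past set. Conversely, any $x\in K$ lies on the boundary of the $h$-invariant future set $\bigcup_jI^+(h^jx)$. So $K$ contains a disc transverse to $E^u$ through each of its points.

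Let $K_0\subset M$ be the projection of $K$. The local unstable leaves of points of $K_0$ cover a neighborhood of $K_0$, and every point of this neighborhood approaches $K_0$ under backward iteration. Hence the backward recurrent points of the neighborhood lie in $K_0$. They are dense, so $K_0$ is open as well as closed. Since $x_0\notin K$, we conclude that $K$ is empty.

Thus $\tM$ is the union of the open set where $x\ll h^jx$ for some $j>0$ and the open set where this holds for some $j<0$. These sets are disjoint, since $x\ll x$ never holds. So the first one is $\tM$. By compactness of $M$, finitely many values of $j$ suffice, and we let $k$ be their product. Finally, the past set $\bigcup_jI^-(h^jx)$ is $h$-invariant, so it has empty boundary and equals $\tM$.
\end{proof}

Call a homeomorphism $h$ of $\tM$ \emph{neutral} if there is no point $x$ with $x\ll hx$ or $hx\ll x$.

\begin{lemma}\label{lem.commute}
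If $z$ is not neutral, then $g$ commutes with $\pi$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem.all}, some nonzero power $\zeta$ of $z$ satisfies $x\ll\zeta x$ for all $x$. The same lemma, applied to $\zeta$, shows that for any $x,y$ we have $y\ll\zeta^jx$ for all large $j$.

Suppose that $\kappa(\gamma)\neq0$. Fix $x$, and take $a$ with $\gamma x\ll\zeta^ax$ and $\gamma^{-1}x\ll\zeta^ax$. Applying a suitable positive or negative power of $g$ to the first relation and using \eqref{eq.twist}, we find a point $y$ with $\gamma y\ll\zeta^{-a-1}y$. Take $d$ with $x\ll\zeta^dy$ and $y\ll\zeta^dx$. For $N\geq1$,
\[
x\ll\zeta^{aN}\gamma^Nx\ll\zeta^{aN+d}\gamma^Ny\ll\zeta^{d-N}y\ll\zeta^{2d-N}x.
\]
For $N>2d$ this gives $x\ll x$, a contradiction.
\end{proof}

\subsection*{Step 2: a neutral lift}

\begin{lemma}\label{lem.neutral}
If $z$ is not neutral, there are integers $q\geq1$ and $p$ such that $g^qz^p$ is neutral and has no fixed point.
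\end{lemma}

\begin{proof}
For $v=(q,p)\in\Z^2$ put $h_v=g^qz^p$. These maps commute with $\pi$ by Lemma \ref{lem.commute}. Let $\mathcal C$ be the set of all $v$ such that $x\ll h_vx$ for some $x$. By Lemma \ref{lem.all}, no nonempty sum of elements of $\mathcal C$ is zero. Hence $\mathcal C$ lies in a closed half-plane: there is a nonzero linear form $\lambda:\R^2\to\R$ with $\lambda\geq0$ on $\mathcal C$. We will show that $\lambda$ is bounded away from zero on $\mathcal C$.

Define
\[
\sigma(x,y)=\inf\{\lambda(v):\ y\ll h_vx\}\in[-\infty,+\infty].
\]
This function is upper semicontinuous, and invariant under the diagonal actions of $g$ and $\pi$. It satisfies $\sigma(x,x)\geq0$ and $\sigma(x,h_vx)=\sigma(x,x)+\lambda(v)$. If $\sigma(x,y)\leq0$ and $\sigma(y,w)\leq0$, then $\sigma(x,w)\leq0$.

Let $y$ be a lift of a backward recurrent point. Let $y^-\ll y\ll y^+$ be the points at distance one from $y$ along its unstable leaf. There are $n_k\to\infty$ and $\gamma_k\in\pi$ with $\gamma_kg^{-n_k}y\to y$. Since $g^{-1}$ contracts unstable leaves, we also have $\gamma_kg^{-n_k}y^\pm\to y$. Invariance and semicontinuity give $\sigma(y^-,y^+)\leq\sigma(y,y)$. The set $I^+(y^-)\cap I^-(y^+)$ contains a ball $B(y,r)$, with $r>0$ independent of $y$. Therefore
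\begin{equation}\label{eq.diamond}
\sigma(w,w')\leq\sigma(y^-,y^+)\leq\sigma(y,y)\quad\text{for all }w,w'\in B(y,r).
\end{equation}
Such points $y$ are dense in the connected space $\tM$. By \eqref{eq.diamond}, $\sigma(y,y)$ has the same value $\sigma_0\in[0,+\infty]$ at all of them.

If $\sigma_0=0$, then \eqref{eq.diamond} gives $\sigma\leq0$ on all pairs of nearby points, and hence on all pairs. This contradicts $\sigma(x,h_vx)\geq\lambda(v)$ when $\lambda(v)>0$. So $\sigma_0>0$. By semicontinuity, $\sigma(x,x)\geq\sigma_0$ for every $x$. This means that $\lambda\geq\sigma_0$ on $\mathcal C$.

One of $\pm(0,1)$ lies in $\mathcal C$, so $\lambda(0,1)\neq0$. Dirichlet's approximation theorem gives $v=(q,p)$ with $q\geq1$ and $|\lambda(v)|<\sigma_0$. Neither $v$ nor $-v$ lies in $\mathcal C$, so $h_v$ is neutral. If $h_v$ fixed a point $x$, it would expand the unstable leaf of $x$ away from $x$. The points $y$ on the positive half of that leaf would then satisfy $y\ll h_vy$, which is impossible.
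\end{proof}

\subsection*{Step 3: from maps to vector fields}
The flow $\theta_t$ makes $\tM$ a principal $\R$-bundle over $\HH^2$. Choose a $\pi$-invariant connection. Given a horizontal vector $w$ at $x$, let $x_w$ be the point reached at time one by the horizontal lift of a geodesic of $\HH^2$, starting at $x$ with velocity $w$. The map
\[
T\tM\to\tM\times\tM,\qquad w+tY(x)\mapsto(x,\theta_t(x_w)),
\]
is a $\pi$-equivariant diffeomorphism which sends the zero section to the diagonal. It identifies the continuous $\pi$-equivariant maps $h:\tM\to\tM$ without fixed points with the nowhere vanishing vector fields $V_h$ on $M$. Write $\simeq$ for homotopy through nowhere vanishing vector fields. We have $V_z=Y$. We also have $V_{\varphi_1}\simeq X$, because $\varphi_t$ has no fixed point for $t>0$ and $V_{\varphi_t}/t\to X$ as $t\to0$.

\begin{lemma}\label{lem.homotopy}
Let $h$ be a homeomorphism of $\tM$ without fixed points, which preserves $\ll$ and commutes with $\pi$. If no point satisfies $hx\ll x$, then $V_h\simeq X$. If no point satisfies $x\ll hx$, then $V_h\simeq-X$.
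\end{lemma}

\begin{proof}
By symmetry it is enough to prove the first assertion. Let $J(x)$ be the set of all $y$ such that $(y,x)$ lies in the closure of the relation $\ll$. It contains $x$, and
\begin{equation}\label{eq.J}
w\ll y,\quad y\in J(x),\quad x\ll x'\qquad\Longrightarrow\qquad w\ll x'.
\end{equation}
It follows that $\tM\setminus J(x)$ is a future set containing the connected set $I^+(x)$. Let $O(x)$ be its component that contains $I^+(x)$.

\smallskip
\emph{The set $O(x)$ is contractible.} It is a connected future set, so it is simply connected by Theorem \ref{thm.C}(2). Its complement contains the backward $\varphi$-orbit of each of its points. Such an orbit is unbounded, since otherwise it would come back close to itself and yield a closed positive curve. So the complement has no compact component. As $\tM\cong\R^3$, Alexander duality gives $H_2(O(x))=0$. A simply connected open $3$-manifold with $H_2=0$ is contractible.

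\smallskip
\emph{We have $h\varphi_1(x)\in O(x)$.} A \emph{zigzag} at $x$ with $m\geq1$ peaks is a sequence
\[
x=v_0\ll p_1\gg v_1\ll p_2\gg\dots\ll p_m\gg v_m=hx.
\]
Zigzags exist, because $\tM$ is connected and nearby points have a common point in their futures. Let $m$ be the least number of peaks of a zigzag at any point. The points with a zigzag of $m$ peaks form a nonempty $\pi$-invariant past set. By Lemma \ref{lem.taut}, every point has such a zigzag.

Take one at $x$. Choose $\eps\in(0,1)$ so that its relations still hold when $v_0,v_1,\dots,v_{m-1},v_m$ are replaced by
\[
\varphi_\eps(x),\ \varphi_\eps(v_1),\ \dots,\ \varphi_\eps(v_{m-1}),\ h\varphi_\eps(x).
\]
The corresponding positive curves form a path from $\varphi_\eps(x)$ to $h\varphi_\eps(x)$. Put $x'=\varphi_{\eps/2}(x)$. Every point of the path lies in the future of $x'$, of $hx'$, or of some $v_j$ with $0<j<m$. If the path met $J(x)$, then \eqref{eq.J} would give
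\[
x'\ll x',\qquad hx'\ll x',\qquad\text{or}\qquad v_j\ll x'.
\]
The first two relations are excluded. The third gives $hv_j\ll hx'\ll p_m$, and so a zigzag at $v_j$ with $m-j$ peaks, against the choice of $m$. Hence the path lies in $O(x)$. Since $O(x)$ is a future set, it also contains $h\varphi_1(x)$.

\smallskip
The set $\{(x,y):y\in O(x)\}$ is open, because a compact path which misses $J(x)$ also misses $J(x'')$ for all $x''$ near $x$. Apply Lemma \ref{lem.weiss} to its quotient by $\pi$, inside the bundle $(\tM\times\tM)/\pi\to M$. The maps $\varphi_1$ and $h\varphi_1$ are then homotopic through equivariant maps which send each $x$ into $O(x)$. These maps have no fixed points, as $x\notin O(x)$. Finally, $h\varphi_t$ has no fixed point for $0\leq t\leq1$, by our two hypotheses on $h$. Therefore
\[
V_h\simeq V_{h\varphi_1}\simeq V_{\varphi_1}\simeq X.\qedhere
\]
\end{proof}

\subsection*{Step 4: a horizontal vector field}
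We claim that $Y\simeq-Y$. If $z$ is neutral, Lemma \ref{lem.homotopy} gives both $Y\simeq X$ and $Y\simeq-X$, and the claim follows.

Suppose that $z$ is not neutral. By Lemma \ref{lem.all}, only one of the relations $x\ll zx$ and $zx\ll x$ can occur anywhere in $\tM$. So $Y\simeq X$ or $Y\simeq-X$, by Lemma \ref{lem.homotopy}. The same lemma, applied to the map $h$ given by Lemma \ref{lem.neutral}, shows that $X\simeq V_h\simeq-X$. The claim follows again.

Let $H$ be the oriented plane bundle of horizontal vectors, so that $TM=H\oplus\R Y$. Take a generic section $s$ of $H$, and a generic homotopy $W_t$ of nowhere vanishing vector fields from $Y+s$ to $-Y+s$. The set
\[
\{(x,t)\in M\times[0,1]:\ W_t(x)\text{ is a positive multiple of }Y(x)\}
\]
is a compact oriented surface whose boundary is $s^{-1}(0)\times\{0\}$. So the integral Euler class of $H$ vanishes, and $H$ has a nowhere vanishing section. By Theorem \ref{thm.horizontal}, $M$ carries an Anosov flow. This proves Theorem \ref{thm.A}. \qed

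\section{Proof of Theorem \ref{thm.B}, examples and final remarks}\label{sec.examples}

\begin{proof}[Proof of Theorem \ref{thm.B}]
The group $\Gamma$ is a triangle group, so its outer automorphism group is finite. Since $H_1(M;\Z)$ has odd order, $M$ has no connected double cover. By Theorem \ref{thm.A}, each of (1) and (2) implies (4). Clearly (3) implies (2).

Assume (4). By Theorem \ref{thm.horizontal}, $M$ covers $T^1\Sigma$, and the geodesic flow lifts to a transitive volume preserving Anosov flow on $M$. Its time-one map is approximated by robustly transitive diffeomorphisms \cite{BD96}, which gives (1). This map is also volume preserving and partially hyperbolic. By \cite[Theorem A]{NORH21}, any such map of a $3$-manifold is isotopic to a stably ergodic diffeomorphism that is not partially hyperbolic. This gives (3).
\end{proof}

Theorem \ref{thm.A} has a numerical consequence that is easy to test. Let $e$ be the Euler number of the fibration and $\chi$ the orbifold Euler characteristic of the base. For a finite cover of a unit tangent bundle, $e\neq0$ and $\chi/e$ is an integer. Passing to a double cover multiplies $|\chi/e|$ by $1$ or $2$. Hence, under the hypotheses of Theorem \ref{thm.A},
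\begin{equation}\label{eq.test}
e\neq0\quad\text{and}\quad 2\chi/e\in\Z.
\end{equation}
Over a given base, only finitely many Seifert manifolds satisfy \eqref{eq.test}.

\subsection*{Manifolds with taut foliations}
Let $q\geq2$ be congruent to $2$, $3$ or $4$ modulo $5$. Let $M_q$ be the Seifert manifold over the sphere with invariants
\[
(2,-1),\quad(3,1),\quad(6q+5,q).
\]
These manifolds are Dehn surgeries on a trefoil knot. They are aspherical and pairwise distinct. Since
\[
\frac12<\frac35,\qquad\frac13<\frac25,\qquad\frac q{6q+5}<\frac15,
\]
the criterion of Jankins and Neumann \cite{JN85} provides a foliation of $M_q$ transverse to the fibers, which is taut. On the other hand,
\[
|e|=\frac5{6(6q+5)},\qquad|\chi|=\frac{6q-1}{6(6q+5)},
\]
so $|2\chi/e|=2(6q-1)/5$ is not an integer. Therefore $M_q$ has no robustly transitive and no stably ergodic diffeomorphism, in any isotopy class.

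\subsection*{Fibered manifolds}
Let $F$ be a closed orientable surface of genus at least two. Let $M$ be the mapping torus of an orientation preserving periodic map of $F$ whose quotient is a sphere with three cone points. Then $e=0$. So $M$ has no robustly transitive or stably ergodic diffeomorphism, although it fibers over the circle.

\subsection*{Circle bundles}
On $F\times S^1$, no diffeomorphism homotopic to the identity is robustly transitive or stably ergodic. The same holds on every oriented circle bundle over $F$ whose Euler number does not divide $2\chi(F)$.

\subsection*{What remains open}
The double cover in Theorem \ref{thm.A} is used only to orient the uniformly hyperbolic line bundle. We have not been able to remove it, and this is the reason for the hypothesis on homology in Theorem \ref{thm.B}. Our argument also gives no conclusion for diffeomorphisms that act with infinite order on the base, since Lemma \ref{lem.neutral} needs a lift that commutes with the deck transformations.

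\begin{thebibliography}{NORH21}

\bibitem[AM07]{AM07} A. Arbieto and C. Matheus, \emph{A pasting lemma and some applications for conservative systems}, Ergodic Theory Dynam. Systems \textbf{27} (2007).

\bibitem[Avi10]{Avi10} A. Avila, \emph{On the regularization of conservative maps}, Acta Math. \textbf{205} (2010).

\bibitem[Bar96]{Bar96} T. Barbot, \emph{Flots d'Anosov sur les vari\'et\'es graph\'ees au sens de Waldhausen}, Ann. Inst. Fourier \textbf{46} (1996).

\bibitem[BFFP23]{BFFP23} T. Barthelm\'e, S. Fenley, S. Frankel and R. Potrie, \emph{Partially hyperbolic diffeomorphisms homotopic to the identity in dimension 3, II: Branching foliations}, Geom. Topol. \textbf{27} (2023).

\bibitem[BFP06]{BFP06} J. Bochi, B. Fayad and E. Pujals, \emph{A remark on conservative diffeomorphisms}, C. R. Math. Acad. Sci. Paris \textbf{342} (2006).

\bibitem[BD96]{BD96} C. Bonatti and L. J. D\'iaz, \emph{Persistent nonhyperbolic transitive diffeomorphisms}, Ann. of Math. \textbf{143} (1996).

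\bibitem[BDP03]{BDP03} C. Bonatti, L. J. D\'iaz and E. Pujals, \emph{A $C^1$-generic dichotomy for diffeomorphisms: weak forms of hyperbolicity or infinitely many sinks or sources}, Ann. of Math. \textbf{158} (2003).

\bibitem[BV00]{BV00} C. Bonatti and M. Viana, \emph{SRB measures for partially hyperbolic systems whose central direction is mostly contracting}, Israel J. Math. \textbf{115} (2000).

\bibitem[BW05]{BW05} C. Bonatti and A. Wilkinson, \emph{Transitive partially hyperbolic diffeomorphisms on 3-manifolds}, Topology \textbf{44} (2005).

\bibitem[BI08]{BI08} D. Burago and S. Ivanov, \emph{Partially hyperbolic diffeomorphisms of 3-manifolds with abelian fundamental groups}, J. Mod. Dyn. \textbf{2} (2008).

\bibitem[CC]{CC} A. Candel and L. Conlon, \emph{Foliations I, II}, Graduate Studies in Mathematics 23 and 60, Amer. Math. Soc., 2000 and 2003.

\bibitem[DPU99]{DPU99} L. J. D\'iaz, E. Pujals and R. Ures, \emph{Partial hyperbolicity and robust transitivity}, Acta Math. \textbf{183} (1999).

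\bibitem[Ghy84]{Ghy84} \'E. Ghys, \emph{Flots d'Anosov sur les 3-vari\'et\'es fibr\'ees en cercles}, Ergodic Theory Dynam. Systems \textbf{4} (1984).

\bibitem[GPS94]{GPS94} M. Grayson, C. Pugh and M. Shub, \emph{Stably ergodic diffeomorphisms}, Ann. of Math. \textbf{140} (1994).

\bibitem[Ham20]{Ham20} A. Hammerlindl, \emph{Horizontal vector fields and Seifert fiberings}, Algebr. Geom. Topol. \textbf{20} (2020).

\bibitem[HP25]{HP25} A. Hammerlindl and R. Potrie, \emph{Horizontality of partially hyperbolic foliations}, arXiv:2503.08077.

\bibitem[HPS18]{HPS18} A. Hammerlindl, R. Potrie and M. Shannon, \emph{Seifert manifolds admitting partially hyperbolic diffeomorphisms}, J. Mod. Dyn. \textbf{12} (2018).

\bibitem[HE73]{HE73} S. Hawking and G. Ellis, \emph{The large scale structure of space-time}, Cambridge University Press, 1973.

\bibitem[JN85]{JN85} M. Jankins and W. Neumann, \emph{Rotation numbers of products of circle homeomorphisms}, Math. Ann. \textbf{271} (1985).

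\bibitem[Ma\~n82]{Man82} R. Ma\~n\'e, \emph{An ergodic closing lemma}, Ann. of Math. \textbf{116} (1982).

\bibitem[Nov65]{Nov65} S. P. Novikov, \emph{The topology of foliations}, Trudy Moskov. Mat. Ob\v s\v c. \textbf{14} (1965).

\bibitem[NORH21]{NORH21} G. N\'u\~nez, D. Obata and J. Rodriguez Hertz, \emph{New examples of stably ergodic diffeomorphisms in dimension 3}, Nonlinearity \textbf{34} (2021).

\bibitem[Pot15]{Pot15} R. Potrie, \emph{Partial hyperbolicity and foliations in $\mathbb T^3$}, J. Mod. Dyn. \textbf{9} (2015).

\bibitem[Pot18]{Pot18} R. Potrie, \emph{Robust dynamics, invariant structures and topological classification}, Proceedings of the International Congress of Mathematicians, Rio de Janeiro, 2018; arXiv:1802.05291.

\bibitem[Sul76]{Sul76} D. Sullivan, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. \textbf{36} (1976).

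\bibitem[Thu76]{Thu76} W. Thurston, \emph{Existence of codimension-one foliations}, Ann. of Math. \textbf{104} (1976).

\bibitem[Wei05]{Wei05} M. Weiss, \emph{What does the classifying space of a category classify?}, Homology Homotopy Appl. \textbf{7} (2005).

\end{thebibliography}

\end{document}
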